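\documentclass[twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\git}{/\!\!/}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\inv}{^{-1}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Isomorphisms and isometries of quotients]{Isomorphisms and Isometries of Symplectic Quotients and Orbit Spaces}
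\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact Lie group with complexification $G$ and let $V$ be a unitary $K$-module. The symplectic quotient $X$ of $V$ at level zero is a K\"ahler cone. We show, for every $K$ and $V$, that the Poisson algebra of smooth functions on $X$ determines this cone up to holomorphic isometry. Conversely, the cone determines the regular functions on $X$ up to normalization. Two $2$-large modules have symplectomorphic quotients if and only if their algebras of $G$-invariants are isomorphic.
Applying symplectic reduction to complexified orthogonal modules, we obtain parallel results for orbit spaces. Two linear orbit spaces are diffeomorphic near their origins if and only if they are isometric, and every isometry between orbit spaces of proper isometric actions is a diffeomorphism. The last statement answers a question of Alexandrino and Lytchak.
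\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $K$ be a compact Lie group with complexification $G$ and let $V$ be a unitary $K$-module. Let $Z\subset V$ be the \emph{real shell}, the zero fiber of the homogeneous moment mapping, and let $X=Z/K$ be the \emph{symplectic quotient}. Restricting invariant smooth functions and invariant real polynomials from $V$ to $Z$ gives Poisson algebras $C^\infty(X)$ and $\R[X]$, the second of which is graded. As a topological space, $X$ is the categorical quotient $Y=V\git G$. The squared norm on $Z$ descends to a function $u$, which is a K\"ahler potential on the principal stratum and makes $X$ a K\"ahler cone.

Given two such quotients, a \emph{K\"ahler isometry\/} $X_1\to X_2$ is an isomorphism of varieties $\psi\colon Y_1\to Y_2$ which commutes with scalar multiplication and satisfies $u_2\circ\psi=u_1$. This is the same as an origin preserving holomorphic isometry (Remark \ref{rem:kahler}). We say that $V$ is \emph{normal\/} if $\R[X]\otimes\C$ is a normal domain. This holds, for example, if $K^0$ is a torus, if $K=\SU_2$, or if $V$ is $2$-large (see \S\ref{sec:background}).

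When are two symplectic quotients isomorphic? This has been studied for several notions of isomorphism, from smooth symplectomorphisms to graded regular ones, usually with one of the groups finite or a torus \cite{FHS,HSS15,HLS}. Herbig, Schwarz and Seaton \cite{HSS23} solved the algebraic problem when the identity components are tori: after one passes to a minimal module, the quotient determines the group and the module. For other groups, even $2$-large modules which are not unitarily equivalent can have symplectomorphic quotients (Example \ref{ex:dual}). We show that what the quotient always remembers is its metric (Proposition \ref{prop:graded}, Theorems \ref{thm:forward} and \ref{thm:converse}).

\begin{mainthm}\label{main:symplectic}
For $i=1$, $2$, let $V_i$ be a unitary module for a compact Lie group $K_i$, with symplectic quotient $X_i$. The following are equivalent.
\begin{enumerate}
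\item The germs of $X_1$ and $X_2$ at their origins are symplectomorphic.
\item There is a graded regular symplectomorphism $X_1\to X_2$.
\item There is a graded regular symplectomorphism $X_1\to X_2$ which is a K\"ahler isometry.
\end{enumerate}
Conversely, any K\"ahler isometry $X_1\to X_2$ induces an isomorphism of the normalizations of the algebras $\R[X_i]\otimes\C$. If $V_1$ and $V_2$ are normal, it is a graded regular symplectomorphism.
\end{mainthm}

For normal modules, then, the K\"ahler cone is a complete invariant of the symplectic quotient. For arbitrary modules, the graded algebra $\C[V]^G$ is a symplectic invariant of $X$. For large modules this algebra is already a complete invariant (Theorem \ref{thm:large}).

\begin{mainthm}\label{main:large}
Suppose that $V_1$ and $V_2$ are $2$-large. Then the germs of $X_1$ and $X_2$ at their origins are symplectomorphic if and only if $\C[V_1]^{G_1}$ and $\C[V_2]^{G_2}$ are isomorphic as $\C$-algebras.
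\end{mainthm}

The orbit space of a proper isometric action also has both a metric and a smooth structure, the latter given by the invariant smooth functions. Alexandrino and Lytchak \cite{AL} asked whether the theorem of Myers and Steenrod holds here: is every isometry between orbit spaces smooth? They settled some special cases. Alexandrino and Radeschi \cite{AR} obtained a positive answer, also for leaf spaces of singular Riemannian foliations, when the isometry preserves the codimension of the orbits or the quotients have no boundary. The difficulty in general is that the metric does not determine the mean curvature of the orbits, hence does not determine the Laplacian on invariant functions. We answer the question in full (Theorem \ref{thm:MS}).

\begin{mainthm}\label{main:MS}
For $i=1$, $2$, let $L_i$ be a Lie group acting properly and isometrically on a connected Riemannian manifold $Q_i$. Then every isometry $Q_1/L_1\to Q_2/L_2$ is a diffeomorphism.
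\end{mainthm}

For linear actions there is a converse, and the classification of orbit spaces becomes a special case of that of K\"ahler cones (Theorem \ref{thm:orbit}).

\begin{mainthm}\label{main:orbit}
For $i=1$, $2$, let $W_i$ be a real orthogonal $K_i$-module. The following are equivalent.
\begin{enumerate}
\item $W_1/K_1$ and $W_2/K_2$ are isometric.
\item The germs of $W_1/K_1$ and $W_2/K_2$ at their origins are diffeomorphic.
\item There is a graded regular isomorphism $W_1/K_1\to W_2/K_2$.
\item The symplectic quotients of $W_1\otimes\C$ and $W_2\otimes\C$ are K\"ahler isometric.
\end{enumerate}
Moreover, an origin preserving map $W_1/K_1\to W_2/K_2$ is an isometry if and only if it is a graded regular isomorphism which preserves the norm.
\end{mainthm}

For finite groups, the representation itself is essentially recovered from the smooth or the metric structure of the quotient \cite{Strub,Swartz}. For infinite groups it is not, and representations with isometric orbit spaces have been studied by Gorodski and Lytchak \cite{GL}. By Theorem \ref{main:orbit}, such representations have isomorphic graded algebras of invariants. In particular, the Hilbert series and coregularity are metric invariants. Combining Theorems \ref{main:symplectic} and \ref{main:orbit} with the slice theorem gives the following.

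\begin{maincor}\label{main:cor}
\begin{enumerate}
\item Two germs of orbit spaces of proper isometric actions are diffeomorphic if and only if their tangent cones are isometric.
\item If the reduced cotangent bundles of two orthogonal modules are symplectomorphic near their origins, then the orbit spaces are isometric, hence diffeomorphic.
\end{enumerate}
\end{maincor}

Lerman, Montgomery and Sjamaar \cite{LMS} conjectured that an orbit space determines its reduced cotangent bundle. Part (2) is the opposite implication for linear actions.

The link between the two halves of the paper is that the real shell of $W\otimes\C$ parameterizes the \emph{horizontal lines\/} of $W$, the affine lines which meet the orbits orthogonally. It leads to the following description of the invariants (Theorem \ref{thm:lines}), on which Theorem \ref{main:MS} rests. For the adjoint representation it is Chevalley's restriction theorem.

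\begin{mainthm}\label{main:lines}
Let $W$ be an orthogonal $K$-module and $F$ a continuous $K$-invariant function on $W$. If the restriction of $F$ to every horizontal line is a polynomial of degree at most $d$, then $F$ is a polynomial of degree at most $d$.
\end{mainthm}

Several ideas we use come from elsewhere. The rescaling argument of \S\ref{sec:graded} follows Schwarz \cite{Sch14}. Lemma \ref{lem:unique} is a form of the uniqueness statement for the hyperk\"ahler metrics of Feix and Kaledin \cite{Feix,Kaledin}. The construction in \S\ref{sec:lines} is modeled on adapted complex structures \cite{GS,LS}, whose behavior under reduction is studied in \cite{Aguilar}. That polynomial inequalities recover the metric of a sphere is known in approximation theory \cite{BLW}; in \S\ref{sec:orbit} we use an equivariant version. Canonical cone structures and metrics on \emph{complex\/} symplectic singularities were recently obtained using K-stability \cite{XZ,Odaka}. Those results are similar in spirit to Theorem \ref{main:symplectic}, but we do not use them.

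\section{Background}\label{sec:background}

Groups need not be connected and actions need not be effective. Let $V$ be a unitary $K$-module with Hermitian form $\langle\,,\rangle$, linear in the first variable, and let $\pi\colon V\to Y$ be the quotient mapping. Then
$$
Z=\{v\in V\mid \langle Av,v\rangle=0\text{ for all }A\in\lie k\}.
$$
We recall the theorem of Kempf and Ness \cite{KN,Sch89}. The points of $Z$ are the points of minimal norm in the fibers of $\pi$. They lie on closed $G$-orbits and satisfy $G_v=(K_v)_\C$. The induced map $X=Z/K\to Y$ is a homeomorphism, by which we identify $X$ and $Y$. Hence
$$
u(y)=\min\{|v|^2\mid \pi(v)=y\}
$$
is continuous and proper, and $u(ty)=|t|^2u(y)$ for $t\in\C$. We call $u$ the \emph{Kempf--Ness function\/} of $V$.

For the following see \cite{Luna,LR,SL}. The principal stratum $Y_\pr$ is smooth, dense and Zariski open in $Y$. Let $H\subset K$ be the isotropy group of a point of $Z$ above $Y_\pr$. Set $K'=N_K(H)/H$, $G'=K'_\C$ and $P=V^H\cap\pi\inv(Y_\pr)$. The points of $P$ lie on closed $G$-orbits and have isotropy group $H_\C$, and $P\to Y_\pr$ is a principal $G'$-bundle. The set $Z\cap P$ is the zero set in $P$ of the moment mapping of $K'$, and $Z\cap P\to Y_\pr$ is a real analytic principal $K'$-bundle. Thus $Y_\pr$ is the K\"ahler quotient of a free action. Its K\"ahler form is $\frac i2\partial\bar\partial u$, and this form gives the Poisson bracket of $C^\infty(X)$ on $Y_\pr$. On $Y_\pr$, the gradient of $u/2$ generates multiplication by positive scalars, and the gradient of $\sqrt u$ has length one. We normalize Poisson brackets so that the Hamiltonian flow of $|v|^2$ is $v\mapsto e^{it}v$.

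\begin{remark}\label{rem:kahler}
Let $\psi\colon Y_1\to Y_2$ be biholomorphic with $\psi(0)=0$, and suppose that $\psi$ is isometric on $Y'=Y_{1,\pr}\cap\psi\inv(Y_{2,\pr})$. If $y\in Y'$, then $ty\in Y'$ for all but finitely many $t\in[0,1]$. Integrating along this segment gives $u_2(\psi(y))\leq u_1(y)$. By symmetry, $u_2\circ\psi=u_1$. Then $\psi$ matches the gradients of $u_1$ and $u_2$, so it commutes with positive scalars. Hence $\psi^*$ sends homogeneous invariants to homogeneous holomorphic functions, which are polynomials, and $\psi$ is a K\"ahler isometry in our sense.
\end{remark}

The module $V$ is \emph{$2$-large\/} if the principal isotropy groups are finite, the complement of $\pi\inv(Y_\pr)$ has codimension at least $2$, and for every $r\geq1$ the points with $r$-dimensional isotropy group have codimension at least $r+2$. In this case $\R[X]\otimes\C$ is the algebra of invariants of the complex shell \cite[\S2.2]{HSS20}, and that shell is normal \cite[\S2.2]{HSS21}. So $V$ is normal. Normality when $K^0$ is a torus or $K=\SU_2$ follows from \cite[Theorems 1.3 and 1.4]{HSS20}.

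To treat symplectic quotients and orbit spaces together, let $E$ be a real orthogonal $K$-module and $C\subset E$ a closed $K$-stable cone containing $E^K$. Our examples are $Z\subset V$ and $C=E$. Let $C^\infty(C/K)$ and $\R[C/K]=\bigoplus_d\R[C/K]_d$ denote the restrictions to $C$ of $C^\infty(E)^K$ and $\R[E]^K$. Homogeneous generators of $\R[C/K]$ embed $C/K$ as a closed subset of some $\R^m$, and $C^\infty(C/K)$ consists of the smooth functions of these generators \cite{Sch75}.

A homeomorphism of such spaces is a \emph{diffeomorphism\/} if it identifies the smooth functions, and a \emph{graded regular isomorphism\/} if it identifies the graded algebras $\R[C/K]$. The second condition implies the first. In the case of symplectic quotients we speak of a \emph{symplectomorphism\/} if the brackets are preserved as well. Maps of germs at the origin are always assumed to preserve the origin.

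For a compact set $\Sigma\subset V$, let $\|\cdot\|_\Sigma$ denote the supremum norm and $\widehat\Sigma$ the polynomial hull.

\begin{lemma}\label{lem:hull}
Let $\Sigma\subset V$ be a nonempty compact set which is stable under $K$ and under scalars of modulus one. Then $y\in Y$ lies in $\pi(\widehat\Sigma)$ if and only if $|f(y)|\leq\|f\|_\Sigma$ for every homogeneous $f\in\C[V]^G$.
\end{lemma}

\begin{proof}
Necessity is clear, so assume the inequalities. The homogeneous components of any $f\in\C[V]^G$ have norm at most $\|f\|_\Sigma$, so $|f(ty)|\leq\|f\|_\Sigma/(1-t)$ for $0<t<1$. Applying this to the powers of $f$ and letting $t\to1$, we get $|f(y)|\leq\|f\|_\Sigma$.

Let $f_1,\dots,f_m$ generate $\C[V]^G$. If $y\notin\pi(\widehat\Sigma)$, then the $f_j-f_j(y)$ have no common zero on $\widehat\Sigma$, which is the maximal ideal space of the uniform closure of the polynomials on $\Sigma$. Hence there are polynomials $g_j$ such that $f=1-\sum_j g_j(f_j-f_j(y))$ satisfies $\|f\|_\Sigma<1$. Averaging over $K$, we may take the $g_j$ invariant. Then $f$ is invariant and $f(y)=1$, a contradiction.
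\end{proof}

\section{From smooth to graded isomorphisms}\label{sec:graded}

Let $C\subset E$ be as in \S\ref{sec:background} and let $r$ denote the norm. A smooth function $f$ near the origin of $C/K$ has an expansion $f(tx)\sim\sum_k t^kf_k(x)$ as $t\to0^+$, with uniquely determined $f_k\in\R[C/K]_k$. It is obtained from the Taylor series of any invariant extension of $f$. We have $f=O(r^d)$ if and only if $f_k=0$ for $k<d$.

\begin{proposition}\label{prop:graded}
Let $\phi$ be a diffeomorphism of the germs of $C_1/K_1$ and $C_2/K_2$ at their origins. Then $\phi_0(x)=\lim_{t\to0^+}t\inv\phi(tx)$ exists and is a graded regular isomorphism. If $\phi$ is a symplectomorphism of symplectic quotients, then so is $\phi_0$.
\end{proposition}

\begin{proof}
The function $\phi^*(r_2^2)$ is smooth, nonnegative and zero at the origin. Its linear term is an invariant linear form on $E_1$ which is nonnegative on $E_1^{K_1}\subset C_1$, so this term vanishes. Hence $r_2\circ\phi=O(r_1)$.

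If $f\in\R[C_2/K_2]_d$, then $\phi^*f=O(r_1^d)$, and we set
$$
\phi_0^*f=(\phi^*f)_d=\lim_{t\to0^+}t^{-d}(\phi^*f)(t\,\cdot).
$$
This defines a homomorphism of graded algebras. Applying it to generators, we see that the limit $\phi_0$ exists, is continuous and induces $\phi_0^*$. If $g$ is smooth and $g=O(r_2^d)$, then $g-g_d=O(r_2^{d+1})$, so $(\phi^*g)_d=\phi_0^*g_d$. It follows that $(\phi\inv)_0$ is inverse to $\phi_0$.

In the symplectic case, let $f=O(r^d)$ and $g=O(r^e)$ be smooth. Subtracting polynomials which vanish on the shell, we can find invariant extensions whose Taylor series begin in degrees $d$ and $e$. Hence $\{f,g\}_{d+e-2}=\{f_d,g_e\}$. So $\phi_0^*$ preserves brackets if $\phi^*$ does.
\end{proof}

In particular, (1) and (2) of Theorem \ref{main:symplectic} are equivalent, and so are (2) and (3) of Theorem \ref{main:orbit}.

\section{Symplectomorphisms and the K\"ahler metric}\label{sec:forward}

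Let $\lie h$ be the centralizer of $K$ in the real symplectic Lie algebra of $V$. We identify it with the space of $K$-invariant real quadratic forms, so that restriction $\lie h\to\R[X]_2$ is a surjective homomorphism of Lie algebras. The connected group of $\lie h$ preserves $Z$ and acts on $X$ by graded regular symplectomorphisms. We call these the \emph{linear automorphisms\/} of $X$.

For $h\in\R[X]_2$, let $\theta_h^t$ be the Hamiltonian flow of $h$ on $X$. On each $\R[X]_d$ it acts as the exponential of $t$ times the bracket with $h$, so it depends only on the Poisson algebra $\R[X]$. The flow $\theta_u^t$ is multiplication by $e^{it}$. Its weights on $\R[X]_d\otimes\C$ are integers between $-d$ and $d$, and the space of weight $d$ is $\C[V]^G_d$.

\begin{theorem}\label{thm:forward}
Let $\phi\colon X_1\to X_2$ be a graded regular symplectomorphism. Then there is a linear automorphism $\alpha$ of $X_1$ such that $\phi\circ\alpha$ is a K\"ahler isometry.
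\end{theorem}

\begin{proof}
Use $\phi$ to identify $X_1$ and $X_2$. We may assume that this space $X$ is not a point. We have two elements $u_1,u_2\in\R[X]_2$, each positive away from the origin and each with periodic flow.

We first arrange that $\{u_1,u_2\}=0$. Let $\lie h$ be the Lie algebra above for $V_1$, and let $J\in\lie h$ be multiplication by $i$, which corresponds to $u_1$. Since $\lie h$ is stable under transposition, it is reductive, with Cartan involution $A\mapsto JAJ\inv$. Hence $\R[X]_2=\lie z\oplus\lie s$, where $\lie z$ is central and $\lie s$ is identified with a semisimple ideal of $\lie h$. The centralizer $\lie c$ of $u_1$ in $\lie s$ is the Lie algebra of a maximal compact subgroup of the adjoint group of $\lie s$. Let $A$ be the component of $u_2$ in $\lie s$. Then $\exp(t\ad A)$ is periodic, so it lies in a conjugate of that maximal compact subgroup. Composing $\phi$ with a linear automorphism, we may assume that $A\in\lie c$. Then $\{u_1,u_2\}=0$.

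Next we show that $u_1=u_2$. Let $\lambda$ be the maximum of $u_2/u_1$, attained at $x\neq0$. The function $h=u_2-\lambda u_1$ has a maximum on $X$ at $x$. The local Hamiltonian flow of any invariant function preserves the shell, so $\{h,f\}(x)=0$ for all $f\in\R[X]$. It follows that $\theta_h^t(x)=x$ for all $t$. Since $u_1$ and $u_2$ commute,
$$
\theta_{u_2}^t(x)=\theta_{u_1}^{\lambda t}(x).
$$
As $x\neq 0$, there is an $f\in\C[V_1]^{G_1}_d$ with $d>0$ and $f(x)\neq0$. Then
$$
f(\theta_{u_2}^t(x))=e^{i\lambda dt}f(x).
$$
But $f\in\R[X]_d\otimes\C$, so the left side is a linear combination of the functions $e^{ikt}$ with $|k|\leq d$. Thus $\lambda\leq1$, i.e., $u_2\leq u_1$. The same argument with the indices exchanged gives $u_1\leq u_2$.

The flows of $u_1$ and $u_2$ now agree. Comparing the spaces of weight $d$ in $\R[X]_d\otimes\C$, we find that $\C[V_1]^{G_1}_d=\C[V_2]^{G_2}_d$ for all $d$. So our map is a K\"ahler isometry.
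\end{proof}

The theorem fails for isomorphisms which do not respect the bracket.

\begin{example}\label{ex:Z3}
Let $K=\Z/3\Z$ act on $V_1=\C^2$ with weights $(1,1)$ and on $V_2=\C^2$ with weights $(1,-1)$. Conjugating the second coordinate gives a graded regular isomorphism $X_1\to X_2$. However, $\C[V_2]^K$ has a nonzero element of degree $2$ and $\C[V_1]^K$ does not. So $X_1$ and $X_2$ are not symplectomorphic near their origins. In particular, the linear isomorphisms of \cite[\S8]{HSS23}, which are linear over $\R$, cannot always be chosen to preserve the bracket.
\end{example}

\section{Recovering the symplectic quotient from its metric}\label{sec:converse}

Let $M=\Spec(\R[X]\otimes\C)$. For $v\in V$ put $v^*=\langle\,\cdot\,,v\rangle\in V^*$. The embedding $v\mapsto(v,v^*)$ identifies $\R[V]\otimes\C$ with $\C[V\oplus V^*]$, and it identifies $M$ with the Zariski closure of $X$ in $(V\oplus V^*)\git G$. Let $\Phi$ be the restriction to $M$ of the Kempf--Ness function of $V\oplus V^*$. It is continuous, and every regular function on $M$ is bounded by a constant times a power of $1+\Phi$. We show that $u$ determines a birational model of $M$ together with the function $\Phi$.

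With the notation of \S\ref{sec:background}, the holomorphic cotangent bundle of $Y_\pr$ is
$$
T^*Y_\pr=\{(v,\eta)\in P\times(V^*)^H\mid\eta(\lie g'v)=0\}/G'.
$$
So we have a morphism $\iota\colon T^*Y_\pr\to(V\oplus V^*)\git G$. Let $s=\partial u$, a real analytic section of $T^*Y_\pr$.

\begin{lemma}\label{lem:birational}
The variety $M$ is irreducible, $\iota$ is a birational morphism to $M$, and $\iota\circ s$ is the restriction to $Y_\pr$ of the inclusion $X\to M$.
\end{lemma}

\begin{proof}
Let $(v,\eta)\in P\times(V^*)^H$. Since $Gv$ is closed and $G_v=H_\C$ fixes $\eta$, the orbit $G(v,\eta)$ is closed with isotropy group $H_\C$. Two such pairs which are conjugate under $G$ are therefore conjugate under $G'$. So $\iota$ is injective, hence birational onto the closure of its image.

The function $|\cdot|^2-u\circ\pi$ is nonnegative on $P$ and zero on $Z\cap P$. Thus for $v\in Z\cap P$ we have $\partial(u\circ\pi)_v=v^*$. This says that $\iota\circ s$ is the inclusion. Since $\partial\bar\partial u$ is nondegenerate, $s(Y_\pr)$ is a totally real submanifold of $T^*Y_\pr$ of maximal dimension. So it is Zariski dense in the irreducible variety $T^*Y_\pr$. Hence the image of $\iota$ has the same closure as $Y_\pr$, namely $M$.
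\end{proof}

\begin{lemma}\label{lem:unique}
Let $Y'\subset Y_\pr$ be nonempty and Zariski open. Then the function $\Phi\circ\iota$ on $T^*Y'$ depends only on the complex manifold $Y'$ and the function $u|_{Y'}$.
\end{lemma}

\begin{proof}
We write $\Phi$ for $\Phi\circ\iota$. At an $H$-fixed point of $V\oplus V^*$ the real moment mapping of $K$ is $H$-invariant, so it vanishes if and only if the moment mapping of $K'$ does. Hence $\Phi$ is also given by the Kempf--Ness function of the $K'$-module $V^H\oplus(V^*)^H$. Now $G'$ acts freely and with closed orbits on $P\times(V^*)^H$. Thus $T^*Y'$ is an open subset of the smooth part of the hyperk\"ahler quotient of $V^H\oplus(V^*)^H$ by $K'$ at level zero \cite{HKLR}. The function $\Phi$ is a real analytic K\"ahler potential for the quotient metric, and the holomorphic symplectic form is the canonical one.

Let $y_i$ be local coordinates on $Y'$ and $\eta_i$ the dual fiber coordinates. Because the metric is hyperk\"ahler, at each point there is a unitary coframe in which $\sum dy_i\wedge d\eta_i$ has its standard form. Hence the complex Hessian of $\Phi$ is a complex symplectic matrix. In particular,
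\begin{equation}\label{eq:symplectic}
\sum_k\bigl(\Phi_{y_i\bar y_k}\Phi_{\eta_j\bar\eta_k}-\Phi_{y_i\bar\eta_k}\Phi_{\eta_j\bar y_k}\bigr)=\delta_{ij}.
\end{equation}
Since $\Phi$ is invariant under $\eta\mapsto e^{it}\eta$, its expansion along the zero section is $\sum_{m\geq0}\Phi^{(m)}$, where $\Phi^{(m)}$ has bidegree $(m,m)$ in $(\eta,\bar\eta)$ and $\Phi^{(0)}=u$. For $m\geq1$, the part of \eqref{eq:symplectic} of bidegree $(m-1,m-1)$ expresses
$$
\sum_k u_{y_i\bar y_k}\Phi^{(m)}_{\eta_j\bar\eta_k}
$$
in terms of $\Phi^{(1)},\dots,\Phi^{(m-1)}$. The matrix $(u_{y_i\bar y_k})$ is invertible, so this determines all the $\Phi^{(m)}_{\eta_j\bar\eta_k}$, and hence $\Phi^{(m)}$. Thus $u$ determines $\Phi$ near the zero section. Since $T^*Y'$ is connected and $\Phi$ is real analytic, $u$ determines $\Phi$ everywhere.
\end{proof}

The following completes the proof of Theorem \ref{main:symplectic}.

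\begin{theorem}\label{thm:converse}
A K\"ahler isometry $\psi\colon X_1\to X_2$ induces an isomorphism of the normalizations of $M_1$ and $M_2$. If $V_1$ and $V_2$ are normal, then $\psi$ is a graded regular symplectomorphism.
\end{theorem}

\begin{proof}
Let $Y'=Y_{1,\pr}\cap\psi\inv(Y_{2,\pr})$ and let $\Psi\colon T^*Y'\to T^*\psi(Y')$ be the cotangent lift of $\psi$. Since $u_2\circ\psi=u_1$, we have $\Psi\circ s_1=s_2\circ\psi$. By Lemma \ref{lem:birational}, $\Psi$ is a birational map from $M_1$ to $M_2$ which agrees with $\psi$ on $Y'\subset X_1$. By Lemma \ref{lem:unique}, $\Phi_2\circ\Psi=\Phi_1$.

Let $f\in\C[M_2]$. On a dense Zariski open subset of $M_1$, the rational function $\Psi^*f$ is bounded by a constant times a power of $1+\Phi_1$. So it is locally bounded on $M_1$, hence integral over $\C[M_1]$. The same holds for $\Psi\inv$, which gives the first assertion.

If the $M_i$ are normal, then $\Psi$ is an isomorphism, and by continuity it restricts to $\psi$ on all of $X_1$. Thus $\psi^*\R[X_2]=\R[X_1]$. The grading is preserved because $\psi$ commutes with scalars. The bracket is preserved because $\psi$ preserves the K\"ahler form on the dense set $Y'$.
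\end{proof}

\section{Large modules}\label{sec:large}

We use two results of Schwarz on $2$-large modules.
\begin{enumerate}
\item[(S1)] Every differential operator of order at most $d$ on $\C[V]^G$ is induced by a $G$-invariant differential operator of order at most $d$ on $V$ \cite{Sch95}. Thus $V$ is admissible in the sense of \cite{Sch14}.
\item[(S2)] If $V_1$ and $V_2$ are admissible and $Y_1\simeq Y_2$, then there is a graded isomorphism $\C[Y_1]\simeq\C[Y_2]$ \cite[Corollary 2.3]{Sch14}.
\end{enumerate}
Since $2$-large modules are normal, Theorem \ref{main:large} follows from Theorem \ref{main:symplectic} and the next result.

\begin{theorem}\label{thm:large}
If $V_1$ and $V_2$ are $2$-large and $Y_1\simeq Y_2$ as varieties, then there is a K\"ahler isometry $X_1\to X_2$.
\end{theorem}

\begin{proof}
By (S2) we may identify $\C[Y_1]$ and $\C[Y_2]$ with one graded algebra $B$. Let $\mathcal D_d$ be the space of differential operators on $B$ of order at most $d$ which lower degrees by $d$, and let $\mathcal D=\bigoplus_d\mathcal D_d$. This algebra depends only on the graded algebra $B$. By (S1), each element of $\mathcal D_d$ is induced by an invariant operator on $V_i$ with constant coefficients which is homogeneous of order $d$.

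For $g\in B$, let $j_i(g)$ be the operator $\bar g(\partial)$, formed in orthonormal coordinates on $V_i$. Then $(f,g)_i=j_i(g)f$ is a positive definite Hermitian form on each $B_d$, and $j_i\colon B\to\mathcal D$ is a conjugate linear isomorphism of graded algebras. Hence $\gamma=j_1\inv j_2$ is a graded automorphism of $B$, and $(f,g)_2=(f,\gamma g)_1$. So $\gamma$ is self-adjoint and positive on each $B_d$. Eigenvalues of $\gamma$ multiply when eigenvectors are multiplied, so the positive square root $\delta$ of $\gamma$ is also an automorphism of $B$. We have $(f,g)_2=(\delta f,\delta g)_1$. Changing our identification by $\delta$, we may assume that the two forms are equal.

Let $\Sigma_i$ be the closed unit ball of $V_i$ and $n_i=\dim V_i$, which we may assume positive. For $f\in B_d$ we have the standard estimates
$$
d!\,\|f\|_{\Sigma_i}^2\leq(f,f)_i\leq\frac{(d+n_i-1)!}{(n_i-1)!}\,\|f\|_{\Sigma_i}^2.
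$$
The first is the Cauchy--Schwarz inequality. The second holds because $(f,f)_i$ is the stated factor times the mean of $|f|^2$ on the unit sphere. Applying them to the powers of $f$ gives
$$
\|f\|_{\Sigma_i}^2=\lim_{k\to\infty}\bigl((f^k,f^k)_i/(kd)!\bigr)^{1/k}.
$$
Thus $\|f\|_{\Sigma_1}=\|f\|_{\Sigma_2}$. Balls are polynomially convex, so Lemma \ref{lem:hull} shows that the sets $\pi_i(\Sigma_i)=\{u_i\leq1\}$ coincide. By homogeneity, $u_1=u_2$.
\end{proof}

\begin{example}\label{ex:dual}
Let $L=\Z/7\Z$ act on $F=\C^4$ with weights $(1,1,1,-3)$ and on $E=\C^2$ with weights $(1,1)$. Let $K=\SU_2\times L$ and
$$
V_1=(\C^2\otimes F)\oplus E,\qquad V_2=(\C^2\otimes F^*)\oplus E.
$$
The $\SL_2$-module $4\C^2$ is $2$-large \cite[Theorem 11.15]{Sch95} and $L$ acts freely on $E\setminus\{0\}$, so $V_1$ and $V_2$ are $2$-large. The quotient of $\C^2\otimes F$ by $\SL_2$ is the cone of decomposable vectors in $\wedge^2F$. As $L\subset\SL(F)$, there is an $L$-equivariant isomorphism $\wedge^2F\simeq\wedge^2F^*$ preserving these cones. Hence $Y_1\simeq Y_2$, and $X_1$ and $X_2$ are symplectomorphic.

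However, $V_1$ and $V_2$ are not isomorphic as complex modules, even after twisting by an automorphism of $K$. Such an automorphism preserves both factors. It would have to be trivial on $L$ in order to preserve the module $V_i^{\SU_2}=E$, and $F\not\simeq F^*$.
\end{example}

\section{Invariants and horizontal lines}\label{sec:lines}

Let $W$ be an orthogonal $K$-module and let $V=W\otimes\C$ with the induced Hermitian form. For $x\in W$ let $\nu_x=(\lie kx)^\perp$ be the normal space of the orbit. For $x,\xi\in W$ and $A\in\lie k$ we have $\langle A(x+i\xi),x+i\xi\rangle=-2i\langle Ax,\xi\rangle$. Hence
$$
Z=\{x+i\xi\mid x\in W,\ \xi\in\nu_x\},
$$
and $X$ is the reduced cotangent bundle of $W$. In particular, $W\subset Z$ and $W/K\subset Y$. The forms $\langle Ax,\xi\rangle$ are alternating. So if $x+i\xi\in Z$, then $x'+i\xi'\in Z$ for all $x'$ and $\xi'$ in the real span of $x$ and $\xi$. The horizontal lines are the lines $x+\R\xi$ with $0\neq\xi\in\nu_x$. Every line through the origin is horizontal.

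Let $W_\pr$ be the open dense set of points with principal isotropy group. Then $W_\pr/K$ is a connected real analytic Riemannian manifold whose geodesics are the images of horizontal segments. For $x\in W_\pr$ the group $K_x$ acts trivially on $\nu_x$, so the slice representation of $G_x$ on $\nu_x\otimes\C$ is trivial. Thus $\pi(x)\in Y_\pr$, and near $x$ the map $\pi$ is a submersion whose fibers are $G$-orbits. A point $z\in Z$ lies above $Y_\pr$ if and only if $K_z$ is a principal isotropy group of $W$.

The following is Theorem \ref{main:lines}.

\begin{theorem}\label{thm:lines}
Let $F\colon W\to\R$ be continuous and $K$-invariant, and suppose that $F$ is a polynomial of degree at most $d$ on every horizontal line. Then $F$ is a polynomial of degree at most $d$.
\end{theorem}

\begin{proof}
We have $F(tx)=\sum_{k\leq d}t^kF_k(x)$ for $t\in\R$. By Lagrange interpolation, each $F_k$ is a fixed linear combination of the functions $x\mapsto F(jx)$, $0\leq j\leq d$. So $F_k$ is continuous, invariant and polynomial on horizontal lines. It is homogeneous of degree $k$, so its degree on these lines is at most $k$. We may therefore assume that $F(tx)=t^dF(x)$ for all $t\in\R$.

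\smallskip
Step 1. \emph{$F$ is real analytic on $W_\pr$.} There are constants $b_j$ such that, on the manifold $W_\pr/K$,
$$
F(p)=\sum_{j=1}^{d+1}b_jF(\exp_p(j\zeta))
$$
for all small tangent vectors $\zeta$ at $p$. Average over $\zeta$ against a smooth radial bump function with small support. Locally in $p$, this expresses $F$ as the integral of $F$ against a smooth kernel. So $F$ is smooth on $W_\pr$. For $x\in W_\pr$ and $\xi\in\nu_x$ we then have
\begin{equation}\label{eq:taylor}
F(x+t\xi)=\sum_{k=0}^d\frac{t^k}{k!}\,D^kF_x(\xi,\dots,\xi).
\end{equation}
Thus $F$ is a polynomial on the slice $x+\nu_x$. Being invariant, it is real analytic near $x$.

\smallskip
Step 2. \emph{Extension to $Y$.} For $z=x+i\xi\in Z$, let $\widetilde F(z)$ be the value at $t=i$ of the polynomial $t\mapsto F(x+t\xi)$. By interpolation, $\widetilde F(z)=\sum_{j=0}^dc_jF(x+j\xi)$ with constants $c_j\in\C$. So $\widetilde F$ is continuous and $K$-invariant on $Z$, and we may regard it as a continuous function on $Y$. It agrees with $F$ on $W/K$.

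By homogeneity, $p(a,b)=F(ax+b\xi)$ is a homogeneous polynomial of degree $d$, and $\widetilde F(z)=p(1,i)$. For $t=\alpha+i\beta$, the real and imaginary parts of $tz$ are $\alpha x-\beta\xi$ and $\beta x+\alpha\xi$. Hence
\begin{equation}\label{eq:homogeneous}
\widetilde F(tz)=p(\alpha+i\beta,-\beta+i\alpha)=p(t,it)=t^d\widetilde F(z),\qquad t\in\C.
\end{equation}

Step 3. \emph{$\widetilde F$ is holomorphic on
$$
\mathcal T=\{\pi(x+i\xi)\mid x\in W_\pr,\ \xi\in\nu_x\}.
$$}
This set is open in $Y_\pr$. It is connected, being the image of the tangent bundle of $W_\pr/K$. By Step 1, the right side of \eqref{eq:taylor} at $t=i$ is real analytic on $W_\pr+iW$. Since $Z\to Y$ has real analytic local sections over $Y_\pr$, the function $\widetilde F$ is real analytic on $\mathcal T$. It is therefore enough to show that $\widetilde F$ is holomorphic near one point.

Let $x_0\in W_\pr$. Near $x_0$, the function $F$ extends to a holomorphic function $F_\C$ on a ball in $V$. It is annihilated by $\lie k$, hence by $\lie g$. So $F_\C=h\circ\pi$ near $x_0$, where $h$ is holomorphic near $\pi(x_0)$. If $x+i\xi\in Z$ is close to $x_0$, then the holomorphic function $t\mapsto F_\C(x+t\xi)$ equals the polynomial \eqref{eq:taylor}, since they agree for real $t$. Thus $F_\C(x+i\xi)=\widetilde F(x+i\xi)$. The map $Z\to Y$ is open, so $\widetilde F=h$ near $\pi(x_0)$.

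\smallskip
Step 4. \emph{Conclusion.} Let $z=x+i\xi\in Z$ lie above $Y_\pr$. By the slice theorem, for small $t>0$ the isotropy group of $x+t\xi$ is $K_x\cap K_\xi=K_z$. So $x+t\xi\in W_\pr$. As $x+t\xi$ is the real part of $(1-it)z$, we get $Y_\pr=\C^\times\cdot\mathcal T$. By \eqref{eq:homogeneous} and Step 3, $\widetilde F$ is holomorphic on $Y_\pr$.

Thus $\widetilde F\circ\pi$ is continuous on $V$ and holomorphic off a proper subvariety. By Riemann's extension theorem it is entire, and by \eqref{eq:homogeneous} it is a homogeneous polynomial of degree $d$. Its restriction to $W$ is $F$.
\end{proof}

\section{Consequences for orbit spaces}\label{sec:orbit}

Let $L$ act properly and isometrically on a connected Riemannian manifold $Q$. The distance between two points of $Q/L$ is the distance between the orbits. We write $[p]$ for the image of $p\in Q$ and $\nu_p$ for the normal space of the orbit at $p$. By the slice theorem, the normal exponential map induces a diffeomorphism $e_p$ from a small ball about the origin of $\nu_p/L_p$ onto the ball of the same radius about $[p]$. In this ball the shortest paths from $[p]$ are exactly the paths $t\mapsto e_p(tv)$, and
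$$
\lim_{t\to0^+}t\inv d(e_p(tv),e_p(tw))=d(v,w).
$$
So $\nu_p/L_p$ is the tangent cone of $Q/L$ at $[p]$. The next lemma is well known, as is the resulting reduction of Theorem \ref{main:MS} to the linear case; compare \cite{AL,AR}.

\begin{lemma}\label{lem:tangent}
Let $\phi\colon Q_1/L_1\to Q_2/L_2$ be an isometry with $\phi([p])=[p']$. Then there is an origin preserving isometry $\phi_p\colon\nu_p/(L_1)_p\to\nu_{p'}/(L_2)_{p'}$ which commutes with positive scalars and satisfies $\phi\circ e_p=e_{p'}\circ\phi_p$ near the origin.
\end{lemma}

\begin{proof}
The map $e_{p'}\inv\circ\phi\circ e_p$ is defined near the origin. It commutes with scalars $0<t\leq1$ because $\phi$ preserves shortest paths. Extend it homogeneously to the whole cone. The limit formula shows that the extension is an isometry.
\end{proof}

\begin{theorem}\label{thm:linearMS}
Let $W_i$ be an orthogonal $K_i$-module, $i=1$, $2$. Every origin preserving isometry $\phi\colon W_1/K_1\to W_2/K_2$ is a graded regular isomorphism.
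\end{theorem}

\begin{proof}
The map $\phi$ preserves the norm and commutes with positive scalars. We use induction on the common dimension $n$ of the quotients. If $n\leq1$, then the quotients are points, lines or half-lines. The algebras of invariants are then generated by $1$, by a linear coordinate or by the squared norm, respectively, and the result is clear.

Let $n\geq2$, let $f\in\R[W_2]^{K_2}$ be homogeneous of degree $d$, and regard $F=f\circ\phi$ as a continuous invariant function on $W_1$. Let $0\neq p\in W_1$ and $\phi([p])=[p']$. Write $\nu_p=\R p\oplus\nu_p^0$ and $\nu_{p'}=\R p'\oplus\nu^0_{p'}$, where the sums are orthogonal. Then
$$
\nu_p/(K_1)_p=\R p\times\nu_p^0/(K_1)_p,
$$
and similarly at $p'$. The isometry $\phi_p$ sends $tp$ to $tp'$ for all $t\in\R$. The coordinate along $\R p$ is determined by the distances to $0$ and $p$, so $\phi_p$ preserves it. Hence $\phi_p$ is the product of the map $tp\mapsto tp'$ and an origin preserving isometry of the second factors. These have dimension $n-1$, so by induction $\phi_p$ is a graded regular isomorphism.

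Now $w\mapsto f(p'+w)$ is a $(K_2)_{p'}$-invariant polynomial of degree at most $d$ on $\nu_{p'}$. By Lemma \ref{lem:tangent},
$$
F(p+v)=f(p'+\phi_p(v))
$$
for small $v\in\nu_p$. So near $p$, the restriction of $F$ to $p+\nu_p$ is a polynomial of degree at most $d$. It follows that $F$ is a polynomial of degree at most $d$ on each horizontal line which misses the origin.

Let $x\in(W_1)_\pr$ be nonzero. Since $\dim\nu_x=n\geq2$, there is a $\xi\in\nu_x$ independent of $x$. For $\epsilon\neq 0$ the lines $\epsilon\xi+\R x$ are horizontal and miss the origin, and they converge to $\R x$ as $\epsilon\to0$. So $F$ is a polynomial of degree at most $d$ on $\R x$. By density, this holds on every line through the origin.

By Theorem \ref{thm:lines}, $F$ is a polynomial, and it is homogeneous of degree $d$. The same argument applies to $\phi\inv$.
\end{proof}

The following is Theorem \ref{main:MS}.

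\begin{theorem}\label{thm:MS}
Every isometry $\phi\colon Q_1/L_1\to Q_2/L_2$ of orbit spaces of proper isometric actions is a diffeomorphism.
\end{theorem}

\begin{proof}
Near any point $[p]$ we have $\phi=e_{p'}\circ\phi_p\circ e_p\inv$. The isotropy groups are compact, so $\phi_p$ is a graded regular isomorphism by Theorem \ref{thm:linearMS}. Hence $\phi_p$ is a diffeomorphism \cite{Sch75}, and $e_p$ and $e_{p'}$ are diffeomorphisms by the slice theorem.
\end{proof}

We turn to the converse. Let $W$ and $V=W\otimes\C$ be as in \S\ref{sec:lines}, and let $q\in\C[V]^G$ be the complexification of the squared norm of $W$. For $z\in V$ we have $|q(z)|\leq|z|^2$, and $q(z)=|z|^2$ if and only if $z\in W$. Hence
\begin{equation}\label{eq:realpoints}
|q|\leq u\text{ on }Y,\qquad W/K=\{y\in Y\mid q(y)=u(y)\}.
\end{equation}

\begin{lemma}\label{lem:norm}
Let $\phi\colon W_1/K_1\to W_2/K_2$ be a graded regular isomorphism which preserves the norm. Then its complexification $\psi\colon Y_1\to Y_2$ is a K\"ahler isometry.
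\end{lemma}

\begin{proof}
For an orthogonal module $W\neq0$ let $\Sigma=\{e^{i\theta}x\mid\theta\in\R,\ x\in W,\ |x|=1\}$. We recall why $\widehat\Sigma$ is the Lie ball. Any $z\in V$ can be written $e^{i\theta}(ae_1+ibe_2)$ with $a\geq b\geq0$ and $e_1,e_2\in W$ orthonormal. (If $\dim W=1$, take $b=0$ and omit $e_2$.) Let $w_1,w_2$ be the linear coordinates on $V$ given by $e_1,e_2$. The form $w_1-iw_2$ has modulus at most $1$ on $\Sigma$ and modulus $a+b$ at $z$. In the coordinates $w_1\mp iw_2$ on $\C e_1+\C e_2$, the set $\Sigma$ contains the unit torus, whose hull is the bidisc, and $z=e^{i\theta}(a+b,a-b)$. Thus $z\in\widehat\Sigma$ if and only if $a+b\leq1$.

We have $|z|^2=a^2+b^2$ and $|q(z)|=a^2-b^2$, so
$$
(a+b)^2=|z|^2+\sqrt{|z|^4-|q(z)|^2}.
$$
On a fiber of $\pi$ the function $q$ is constant, so this expression is smallest where $|z|$ is smallest. Hence
$$
\pi(\widehat\Sigma)=\{\ell\leq1\},\qquad\text{where }\ell=u+\sqrt{u^2-|q|^2}.
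$$

For a homogeneous invariant $f$, the norm $\|f\|_\Sigma$ is the maximum of $|f|$ on the unit sphere of $W$. So $\psi^*$ preserves these norms. By Lemma \ref{lem:hull}, $\psi$ maps $\{\ell_1\leq1\}$ onto $\{\ell_2\leq1\}$, and by homogeneity $\ell_2\circ\psi=\ell_1$. Also $q_2\circ\psi=q_1$. Since $2u=\ell+|q|^2/\ell$ away from the origin, we get $u_2\circ\psi=u_1$.
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $\psi\colon Y_1\to Y_2$ be a K\"ahler isometry with $\psi(W_1/K_1)=W_2/K_2$. Then $\psi$ restricts to an isometry of the orbit spaces.
\end{lemma}

\begin{proof}
Let $x\in W_\pr$ and $\xi\in\nu_x$. The complex line $x+\C\xi$ lies in $Z$, so $u(\pi(x+t\xi))=|x+t\xi|^2$ for $t\in\C$. Applying $\partial^2/\partial t\,\partial\bar t$, we see that the K\"ahler metric of $Y_\pr$ restricts to the quotient metric of $W_\pr/K$.

Let $\Omega\subset W_1$ be the set of points lying above $Y_{1,\pr}\cap\psi\inv(Y_{2,\pr})$. It is the complement of a proper real algebraic subset. A shortest segment from $x\in\Omega$ to another orbit is horizontal, and all but finitely many of its points lie in $\Omega$. By the first paragraph, $\psi$ preserves the length of its image in the orbit space. As $\Omega$ is dense, $\psi$ does not increase distances. The same holds for $\psi\inv$.
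\end{proof}

\begin{lemma}\label{lem:realform}
Let $\psi\colon Y_1\to Y_2$ be any K\"ahler isometry. Then there is a unitary $K_1$-automorphism $g$ of $V_1$ such that $\psi\circ g$ maps $W_1/K_1$ onto $W_2/K_2$.
\end{lemma}

\begin{proof}
Let $p=\psi^*q_2$, an invariant quadratic form on $V_1$. By \eqref{eq:realpoints}, $|p|\leq u_1$ on $Y_1$ and $\psi\inv(W_2/K_2)=\{\Re p=u_1\}$. Let $E_a$ be the eigenspace of the real quadratic form $\Re p$ with eigenvalue $a$. It is a $K_1$-stable real subspace, and $iE_a=E_{-a}$.

Let $a>0$. Then $E_a$ and $iE_a$ are orthogonal, so the Hermitian form is real on $E_a$. For $v\in E_a$ and $A\in\lie k_1$, the number $\langle Av,v\rangle$ is then both real and imaginary. Hence $E_a\subset Z_1$. On $E_a$ we get $a|v|^2=\Re p(v)\leq|v|^2$, so $E_a=0$ for $a>1$. It follows that
$$
\psi\inv(W_2/K_2)=\pi_1(E_1).
$$
In particular, $\pi_1(E_1)$ is Zariski dense in $Y_1$.

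Now $E_1\oplus iE_1\simeq E_1\otimes\C$ is a submodule of $W_1\otimes\C$. So $W_1\simeq E_1\oplus W'$ for a real module $W'$, and the orthogonal complement of $E_1\oplus iE_1$ is isomorphic to $W'\otimes\C$. If $W'\neq0$, its squared norm gives a nonzero element of $\C[V_1]^{G_1}$ which vanishes on $E_1$. This contradicts density. Thus $E_1\simeq W_1$ as real $K_1$-modules, hence also as orthogonal modules. An equivariant isometry $W_1\to E_1$ extends complex linearly to the required $g$.
\end{proof}

\begin{theorem}\label{thm:orbit}
Conditions (1)--(4) of Theorem \ref{main:orbit} are equivalent. An origin preserving map $W_1/K_1\to W_2/K_2$ is an isometry if and only if it is a graded regular isomorphism which preserves the norm.
\end{theorem}

\begin{proof}
The second assertion follows from Theorem \ref{thm:linearMS} and Lemmas \ref{lem:norm} and \ref{lem:restrict}. Conditions (2) and (3) are equivalent by Proposition \ref{prop:graded}.

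Assume (1), and let $\phi$ be an isometry with $\phi(0)=[p]$. Suppose that $p\neq0$. Every shortest path from the origin of $W_1/K_1$ extends to a ray. Hence the shortest path from $[p]$ to $0$ extends to a point $[w]$ with $|w|=|p|$ and $d([p],[w])=2|p|$. Then $kp=-w$ for all $k\in K_2$, so $p$ is a fixed vector. Composing $\phi$ with translation by $-p$, we may assume that $\phi(0)=0$. Now Theorem \ref{thm:linearMS} gives (3).

Assume (3), and let $\phi$ be a graded regular isomorphism. The pullback of the squared norm is a positive definite invariant quadratic form on $W_1$. So it equals $|ax|^2$, where $a$ is a positive symmetric operator commuting with $K_1$. Then $\phi\circ a\inv$ preserves the norm, and Lemma \ref{lem:norm} gives (4).

Finally, (4) implies (1) by Lemmas \ref{lem:realform} and \ref{lem:restrict}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:cor}]
The germ of $Q/L$ at $[p]$ is diffeomorphic to the germ at the origin of its tangent cone $\nu_p/L_p$. So (1) is the equivalence of (1) and (2) in Theorem \ref{main:orbit}. In the situation of (2), Theorem \ref{main:symplectic} provides a K\"ahler isometry of the symplectic quotients of the complexified modules. Now apply Theorems \ref{main:orbit} and \ref{main:MS}.
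\end{proof}

\begin{thebibliography}{HKLR87}

\bibitem[Agu01]{Aguilar} R. Aguilar, \emph{Symplectic reduction and the homogeneous complex Monge--Amp\`ere equation}, Ann. Global Anal. Geom. \textbf{19} (2001).

\bibitem[AL11]{AL} M. M. Alexandrino and A. Lytchak, \emph{On smoothness of isometries between orbit spaces}, Riemannian geometry and applications (Proceedings RIGA 2011), Ed. Univ. Bucure\c sti, 2011.

\bibitem[AR15]{AR} M. M. Alexandrino and M. Radeschi, \emph{Isometries between leaf spaces}, Geom. Dedicata \textbf{174} (2015).

\bibitem[BLW04]{BLW} L. Bos, N. Levenberg and S. Waldron, \emph{Metrics associated to multivariate polynomial inequalities}, Advances in constructive approximation (Vanderbilt 2003), Nashboro Press, 2004.

\bibitem[FHS13]{FHS} C. Farsi, H.-C. Herbig and C. Seaton, \emph{On orbifold criteria for symplectic toric quotients}, SIGMA \textbf{9} (2013).

\bibitem[Fei01]{Feix} B. Feix, \emph{Hyperk\"ahler metrics on cotangent bundles}, J. Reine Angew. Math. \textbf{532} (2001).

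\bibitem[GL14]{GL} C. Gorodski and A. Lytchak, \emph{On orbit spaces of representations of compact Lie groups}, J. Reine Angew. Math. \textbf{691} (2014).

\bibitem[GS91]{GS} V. Guillemin and M. Stenzel, \emph{Grauert tubes and the homogeneous Monge--Amp\`ere equation}, J. Differential Geom. \textbf{34} (1991).

\bibitem[HLS20]{HLS} H.-C. Herbig, E. Lawler and C. Seaton, \emph{Constructing symplectomorphisms between symplectic torus quotients}, Beitr. Algebra Geom. \textbf{61} (2020).

\bibitem[HSS15]{HSS15} H.-C. Herbig, G. W. Schwarz and C. Seaton, \emph{When is a symplectic quotient an orbifold?}, Adv. Math. \textbf{280} (2015).

\bibitem[HSS20]{HSS20} H.-C. Herbig, G. W. Schwarz and C. Seaton, \emph{Symplectic quotients have symplectic singularities}, Compos. Math. \textbf{156} (2020); arXiv:1706.02089.

\bibitem[HSS21]{HSS21} H.-C. Herbig, G. W. Schwarz and C. Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, arXiv:2108.07306.

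\bibitem[HSS23]{HSS23} H.-C. Herbig, G. W. Schwarz and C. Seaton, \emph{Isomorphisms of symplectic torus quotients}, arXiv:2306.17349.

\bibitem[HKLR87]{HKLR} N. J. Hitchin, A. Karlhede, U. Lindstr\"om and M. Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. \textbf{108} (1987).

\bibitem[Kal01]{Kaledin} D. Kaledin, \emph{A canonical hyperk\"ahler metric on the total space of a cotangent bundle}, Quaternionic structures in mathematics and physics (Rome, 1999), World Scientific, 2001.

\bibitem[KN79]{KN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979.

\bibitem[LS91]{LS} L. Lempert and R. Sz\H oke, \emph{Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math. Ann. \textbf{290} (1991).

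\bibitem[LMS93]{LMS} E. Lerman, R. Montgomery and R. Sjamaar, \emph{Examples of singular reduction}, Symplectic geometry, London Math. Soc. Lecture Note Ser. 192, 1993.

\bibitem[Lun73]{Luna} D. Luna, \emph{Slices \'etales}, Bull. Soc. Math. France, M\'emoire \textbf{33} (1973).

\bibitem[LR79]{LR} D. Luna and R. W. Richardson, \emph{A generalization of the Chevalley restriction theorem}, Duke Math. J. \textbf{46} (1979).

\bibitem[Oda26]{Odaka} Y. Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

\bibitem[Sch75]{Sch75} G. W. Schwarz, \emph{Smooth functions invariant under the action of a compact Lie group}, Topology \textbf{14} (1975).

\bibitem[Sch89]{Sch89} G. W. Schwarz, \emph{The topology of algebraic quotients}, Topological methods in algebraic transformation groups, Progr. Math. 80, Birkh\"auser, 1989.

\bibitem[Sch95]{Sch95} G. W. Schwarz, \emph{Lifting differential operators from orbit spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{28} (1995).

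\bibitem[Sch14]{Sch14} G. W. Schwarz, \emph{Quotients, automorphisms and differential operators}, J. Lond. Math. Soc. (2) \textbf{89} (2014); arXiv:1201.6369.

\bibitem[SL91]{SL} R. Sjamaar and E. Lerman, \emph{Stratified symplectic spaces and reduction}, Ann. of Math. (2) \textbf{134} (1991).

\bibitem[Str82]{Strub} R. Strub, \emph{Local classification of quotients of smooth manifolds by discontinuous groups}, Math. Z. \textbf{179} (1982).

\bibitem[Swa02]{Swartz} E. Swartz, \emph{Matroids and quotients of spheres}, Math. Z. \textbf{241} (2002).

\bibitem[XZ26]{XZ} C. Xu and Z. Zhuang, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, with an appendix by H. Guenancia, arXiv:2606.02401.

\end{thebibliography}

\end{document}
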